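\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}
\title[Linear normality for large pseudoindex]{A linear normality theorem for
Fano manifolds of large pseudoindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a Fano manifold of dimension $n$ and pseudoindex at least
$(n+3)/2$, the tangent map of the minimal rational curves through a general
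point is defined by a complete linear system. In particular, the variety of
lines through a general point of a prime Fano manifold of index at least
$(n+3)/2$ is linearly normal. Zak's theorem gives this only for index greater
than $(2n+2)/3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Much of the geometry of a Fano manifold $X$ can be read from the rational
curves of minimal degree through a general point $x$. Their tangent directions
form a subvariety of $\PP(T_xX)$, the \emph{variety of minimal rational
tangents}; see \cite{Hw,Ke,HM04}. Its projective properties have been used to
control the deformations, automorphisms and maps of $X$ \cite{HM05,FH}. Four
such properties appear together as hypotheses in the work of Hwang and Mok
\cite{HM05}: smoothness, irreducibility, nondegeneracy and linear normality.

The standard class on which to study them is that of \emph{prime Fano manifolds
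of high index}. These are the embedded Fano $n$-folds whose Picard group is
generated by the hyperplane class and whose index $\iota$ is at least
$(n+3)/2$. Their minimal rational curves are lines, and the lines through $x$
form a smooth, irreducible, nondegenerate subvariety of $\PP^{n-1}$ of dimension
$\iota-2$; see \cite{Hw} and \cite[Proposition 1.8]{Ru}. Less is known about the
fourth property. By Zak's theorem \cite{Za}, a smooth nondegenerate subvariety
of $\PP^{n-1}$ of dimension greater than $\frac23(n-2)$ is linearly normal. This
settles the range $\iota>(2n+2)/3$. Zak's bound is optimal for arbitrary
subvarieties, so below it one has to use the geometry of $X$. Moreover, when the
generator of the Picard group is not very ample, the variety of minimal rational
tangents can be singular even for very large index \cite{HK}, and Zak's theorem
does not apply at all. To our knowledge, linear normality has been open in both
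situations.

In this paper we prove linear normality in the whole high index range. We need
no embedding of $X$, and the index can be replaced by the pseudoindex.

\subsection{Main results and ideas of proof}
\subsubsection{Linear normality}
Let $X$ be a complex Fano manifold of dimension $n$. The \emph{degree} of a curve
always means its anticanonical degree, and the \emph{pseudoindex} $\iota$ is the
least degree of a rational curve on $X$. We assume that
\begin{equation}\label{eq:hyp}
2\iota\geq n+3 .
\end{equation}
Call a rational curve \emph{short} if its degree is less than $2\iota$. Minimal
rational curves through a general point have degree at most $n+1$, so they are
short.

For general $x\in X$, let $\cK_x$ be the space of short rational curves
$f:(\PP^1,p)\to(X,x)$, taken up to isomorphism. It is smooth and projective. Let
$L$ be the line bundle on $\cK_x$ with fiber $T_p^*\PP^1$. Pulling back
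covectors gives a linear map
\begin{equation}\label{eq:main}
T_x^*X\longrightarrow H^0(\cK_x,L),\qquad \xi\longmapsto \xi\circ df_p .
\end{equation}
Its image is the linear system defining the tangent map
$\tau_x:\cK_x\to\PP(T_xX)$, which is a finite morphism by \cite{Ke}.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $X$ be a Fano manifold of dimension $n$ and pseudoindex at least $(n+3)/2$.
Then \eqref{eq:main} is an isomorphism for general $x\in X$. In particular, the
variety of minimal rational tangents at $x$ is linearly normal.
\end{theorem}

The point of the theorem is surjectivity. For embedded manifolds it has the
following consequence, in which no Fano hypothesis appears.

\begin{corollary}\label{cor:lines}
Let $Y$ be a smooth $n$-dimensional subvariety of a projective space and let
$y\in Y$ be general. Let $\mathcal L\subset\PP(T_yY)$ be an irreducible
component of the variety of lines of $Y$ through $y$. If
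$\dim\mathcal L\geq(n-1)/2$, then $\mathcal L$ is linearly normal in its span.
This applies to every prime Fano manifold of high index.
\end{corollary}

\subsubsection{Sketch of the proof}
Let $\cE_x$ be the cokernel of \eqref{eq:main}. These spaces form a vector
bundle $\cE$ on an open subset of $X$. Take $s\in H^0(\cK_x,L)$. If $s$ came
from a covector, it would make sense on curves of every degree through $x$, and
it would not change when a tail is attached to the curve. We first show that
\emph{every} $s$ has a unique extension with these properties
(Theorem~\ref{thm:rec}). The proof is by induction on the degree. The inductive
step takes place on an affine cone of quasimaps with a $\C^*$-action. After a
root of the equation of the boundary is extracted, the obstruction to extending
$s$ has negative weight, while the group containing it has only nonnegative
weights. This needs the bad locus of the cone to have codimension at least
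three, which is what \eqref{eq:hyp} provides.

Next, let $f$ be a curve from $x$ to a point $y$. We attach a short curve to $f$
at $y$ and differentiate $s$ in the direction which smooths the node. The result
is a section of $L$ on $\cK_y$, well defined modulo $T_y^*X$. This transports
the class $[s]\in\cE_x$ to $\cE_y$. We show that the outcome does not depend on
$f$, so that $[s]$ extends to a section of $\cE$. The obstruction to lifting it
to a section of $L$ on the universal family of short curves lies in
$H^1(X,\Omega_X^1)\cong\C$, and it vanishes. Since $L$ has degree $-2$ on the
members of that family, we get $[s]=0$.

\begin{remark}
Several ingredients are borrowed. The contraction from stable maps to quasimaps
is due to Givental \cite{Gi}; see also \cite[Lemma 2.6]{LLY}. Studying curves
through two points by way of their boundary is a theme of de Jong and Starr
\cite{dJS}. Lemma~\ref{lem:weights} combines the local form of
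Grauert--Riemenschneider vanishing used by Hartshorne and Ogus \cite{HO} with a
bound on weights familiar from graded singularities \cite{Fl}. The description
of the smoothing of a node by a section with a simple pole is that of Graber,
Harris and Starr \cite{GHS}. For prime Fano manifolds, the injectivity of
\eqref{eq:main} is the known nondegeneracy recalled above.
\end{remark}

\begin{remark}
The theorem fails for $2\iota=n+1$. On a cubic threefold, $\cK_x$ consists of
six points, so $h^0(\cK_x,L)=6>3$. We do not decide the case $2\iota=n+2$, and
we prove nothing about higher powers of $L$.
\end{remark}

\subsection{Outline}
In \S\ref{sec:background} we recall the facts on free stable maps that we need
and define compatible systems of sections. In \S\ref{sec:cone} we construct the
cone of quasimaps and prove an extension result for its boundary. The induction
on the degree is carried out in \S\ref{sec:rec}. In \S\ref{sec:transport} we
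construct the transport and prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:lines}. The example in \S\ref{sec:example} shows that a bound
on the degrees of the curves through a general point would not be enough.

\medskip
\noindent\textbf{Notations}: We work over $\C$, and $\PP(V)$ is the space of
lines in $V$. From now on $X$ satisfies \eqref{eq:hyp}. If $n\leq3$, then
$\iota\geq n$ and $X$ is $\PP^n$ or a quadric threefold \cite{CMS,Mi}, for which
the theorem is clear. So we assume $n\geq4$, and hence $\iota\geq4$. A function
$h$ on a space with a $\C^*$-action has \emph{weight} $k$ if
$h(\lambda\cdot w)=\lambda^kh(w)$.

\section{Background on free stable maps}\label{sec:background}
A map $f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is nef, and \emph{very free} if
$f^*T_X$ is ample. We use the following standard facts; see
\cite[II.3, IV.3, V.2]{Ko} and \cite[Chapters 4 and 5]{De}.
\begin{enumerate}
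\item[(F1)] $X$ is simply connected, and any two of its points are joined by a
very free curve. For such a curve $H^1(f^*T_X(-2))=0$. Hence the tangent vectors
of the free curves through any point $z$ span $T_zX$.
\item[(F2)] The union of the non-free rational curves of degree at most $d$ has
closure $\Sigma_d\neq X$.
\item[(F3)] A general deformation of a free curve misses a given subset of
codimension two and is transverse to a given reduced divisor.
\end{enumerate}
We also use Wi\'sniewski's theorem \cite{Wi} that a Fano manifold with
$\iota>n/2+1$ has Picard number one. Thus
\begin{equation}\label{eq:h11}
H^1(X,\Omega^1_X)=\C\cdot c_1(X).
\end{equation}

\subsection{Moduli spaces}
A stable map of genus zero is \emph{free} if it is free on each component. For
$d>0$, let $G_d$ be the stack of free stable maps $(C,p,f)$ of degree $d$ with
one marked point. As $H^1(C,f^*T_X(-p))=0$, the stack $G_d$ is smooth over the
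product of $X$ with the stack of pointed prestable curves. In particular the
evaluation map $G_d\to X$ is smooth. Let $M_d(z)$ be its fiber over $z\in X$,
and let
\[
\pi:N_d(z)\longrightarrow M_d(z)
\]
be the universal curve. The stack $N_d(z)$ parameterizes free stable maps
$(C,p,q,f)$ with $f(p)=z$. We write $\ev:N_d(z)\to X$ for evaluation at $q$. All
these stacks are smooth, and the reducible curves form a normal crossing divisor
in each. On each of them $L$ denotes the cotangent line at $p$. The cotangent
line at $q$ is denoted by $L'$.

Two divisors of $N_d(z)$ will be used. The first is the section $\Delta$ of
$\pi$ given by $p$. There $p$ and $q$ lie on a contracted component with one
node. We have $L=\pi^*L(\Delta)$, and $L|_\Delta$ is trivial. So a section $s$
of $L$ on $M_d(z)$ gives a section $\pi^*s$ of $L$ on $N_d(z)$ which vanishes on
$\Delta$, and every section vanishing on $\Delta$ arises in this way.

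The second is the reduced divisor $S$ of curves with a node separating $p$ from
$q$. For any $(C,p,q)$, let $t\in H^0(C,\cO(p))$ be a nonzero function with
$t(q)=0$. It is unique up to a scalar. It is a coordinate on the component
containing $p$, and it is constant on the other components. The section
\[
\vartheta=d(1/t)_p\otimes dt_q\in H^0(N_d(z),L\otimes L')
\]
does not depend on the scalar, and its divisor is $S$ (compare \cite{LP}).
Indeed, it vanishes exactly on $S$. On a smoothing of $C_0\cup C_1$ with smooth
total space, where $p\in C_0$ and $q\in C_1$, the function $t$ has divisor
$q+C_1-p$. So the order of vanishing is one.

A stable map of degree less than $2\iota$ has exactly one non-contracted
component, and is birational on it. Fix a dense open set
$X^\circ\subset X\setminus\Sigma_{2\iota}$. Over $X^\circ$ the map
$\bigsqcup_{e<2\iota}G_e\to X$ is smooth and proper, with fibers $\cK_z$. After
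shrinking $X^\circ$, we may assume that the direct image of $L$ is locally free
and commutes with base change, and that \eqref{eq:main} has constant rank. The
cokernels then form a vector bundle $\cE$ on $X^\circ$.

A point is \emph{very general} if it lies in $X^\circ\setminus\bigcup_d\Sigma_d$.
Such points are dense in the classical topology. If an irreducible curve
contains one of them, then all but countably many of its points are very
general. It suffices to prove Theorem~\ref{thm:main} at one very general point.

\subsection{Compatible systems}
Gluing the point $q$ of one curve to the marked point of another defines
\[
\gamma:N_d(z)\times_XG_e\longrightarrow M_{d+e}(z),\qquad (b,g)\longmapsto b\cup g .
\]
This map is unramified, of codimension one, with conormal bundle $L'\boxtimes L$.

\begin{definition}
A \emph{compatible system} at $z$ is a family of sections
$s_d\in H^0(M_d(z),L)$, $d>0$, such that
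\begin{equation}\label{eq:compatible}
s_{d+e}(b\cup g)=(\pi^*s_d)(b)\qquad\text{for all }(b,g)\in N_d(z)\times_XG_e .
\end{equation}
\end{definition}

Thus removing a tail does not change the value of $s$. Every $\xi\in T_z^*X$
defines a compatible system $f\mapsto\xi\circ df_p$. We call these systems
\emph{linear}.

\section{Geometry of the cone of based quasimaps}\label{sec:cone}
Throughout this section $z$ is very general and $d\geq2\iota$.

\subsection{Construction of the cone}
Embed $X$ in $\PP(V)$ by $|{-mK_X}|$ for some $m>0$. Put $D=md$, choose
$\hat z\in V$ over $z$, and consider the affine space
\[
A=\{\hat z\,t^D+a_1t^{D-1}+\dots+a_D : a_i\in V\},
\]
where $a_i$ has weight $i$. The space $R_d$ of maps $\PP^1\to X$ of degree $d$
sending $\infty$ to $z$ is locally closed in $A$. We use the notation $R_{d_0}$
in every degree $d_0\geq0$. All curves through $z$ are free, so $R_{d_0}$ is
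empty or smooth of pure dimension $d_0$.

Let $\overline N$ be the closure of $N_d(z)$ in the stack of all two-pointed
stable maps, and let $\cT\to\overline N$ be the total space of $L^\vee$. A point
of $\cT$ is a stable map $(C,p,q,f)$ together with a vector $v\in T_pC$.
Sections of $L^k$ are functions of weight $k$ on $\cT$.

Suppose $v\neq0$, and normalize $t$ by $d(1/t)(v)=1$. This identifies the
component $C_0$ containing $p$ with $\PP^1$. Put $f_0=f|_{C_0}\in R_{d_0}$. The
rest of $C$ consists of trees attached at distinct points $t_j\in\C$. By
stability their degrees $e_j$ are positive, so $e_j\geq\iota$. Set
\[
\kappa(C,p,q,f,v)=\Big(\prod_j(t-t_j)^{me_j}f_0(t),\ f(q)\Big)\in A\times X .
\]
The first entry is the image of $(f,t):C\to\PP(V)\times\PP^1$ under Givental's
contraction, which is a morphism \cite{Gi,LLY}. Its coefficients $a_i$ are
homogeneous of degree $i$ in $v$. So they are sections of $V\otimes L^i$, and
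$\kappa$ extends to all of $\cT$. These sections have no common zero on
$\overline N$, since at such a point $C_0$ would be contracted and have only two
special points. Hence $\kappa$ is proper.

Let $\cT^\circ\subset\cT$ be the open set where $v\neq0$ and one of the following
holds:
\begin{enumerate}
\item[(i)] $C$ is irreducible;
\item[(ii)] $C=C_0\cup C_1$ has two components, $q\in C_1$, the curve
$f_1=f|_{C_1}$ is short, and $f(q)\neq f_0(0)$.
\end{enumerate}
The points of type (i) form a dense open set isomorphic to $R_d$. In (ii) the
curve $f_1$ need not be free, but it is free if $f(q)\in X^\circ$.

A short two-pointed stable map whose marked points have distinct images is
irreducible. So whether a point lies in $\cT^\circ$ depends only on its image
under $\kappa$. Points of $\cT^\circ$ have no automorphisms. By bend-and-break,
only finitely many short curves pass through two distinct points. Therefore
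$\cT^\circ\to\kappa(\cT^\circ)$ is finite and birational.

Let $W$ be the normalization of $\kappa(\cT)$, and let $W^\circ\subset W$ be the
open set lying over $\kappa(\cT^\circ)$. Then $W$ has pure dimension $d$, and
$W^\circ$ is the normalization of $\cT^\circ$. For an affine open set
$U\subset X$, the part $W_U$ over $U$ is affine, and $\cO(W_U)$ has only
nonnegative weights.

\begin{lemma}\label{lem:codim}
The set $W\setminus W^\circ$ has codimension at least three in $W$. The
complement of $R_d$ in its closure in $A$ also has codimension at least three.
\end{lemma}
\begin{proof}
We bound the dimension of $\kappa(\cT\setminus\cT^\circ)$. The image of the zero
section has dimension at most $n\leq d-3$. Suppose $v\neq0$. Let $k$ be the
number of trees with $t_j\neq0$. Let $e$ be the degree of the tree at $t=0$,
with $e=0$ if there is none. For fixed discrete data, the polynomial moves in a
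family of dimension at most
\begin{equation}\label{eq:count}
d_0+k\leq d-e-k(\iota-1).
\end{equation}
Unless $C$ is irreducible, this is at most $d-\iota+1\leq d-3$. This proves the
second assertion. For the first we must add the contribution of $y=f(q)$.

If $y=f_0(0)$, then $y$ is determined by the polynomial and we are done. This
includes the case $e=0$. If $e\geq2\iota$, the dimension is at most
$d-2\iota+n\leq d-3$.

There remains the case $\iota\leq e<2\iota$ and $y\neq f_0(0)$. Here $k\geq1$,
since the point is not in $\cT^\circ$. If $y\notin X^\circ$, the dimension is at
most
\[
d-\iota-(\iota-1)+(n-1)=d-2\iota+n\leq d-3 .
\]
If $y\in X^\circ$, then $y$ lies on a free curve of degree $e$ through $f_0(0)$.
Such curves sweep out a set of dimension at most $e-1$. By \eqref{eq:count} the
dimension is then at most $d-\iota$.
\end{proof}

Let $U\subset X$ be affine, with a nowhere vanishing section $\hat y$ of
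$\cO(-1)\subset V\otimes\cO_U$. Over $U$ we can write $a_D=c\,\hat y$, where $c$
is a function of weight $D$. On $\cT^\circ$ it vanishes exactly at the points of
type (ii). Near such a point, let $\varepsilon$ be the smoothing parameter of
the node and let $e=\deg f_1$. Then
\begin{equation}\label{eq:order}
c=(\text{unit})\cdot\varepsilon^{me},\qquad 0<me\leq D-1 .
\end{equation}
Indeed, both functions are pulled back from the corresponding stack for
$\PP(V)$, which is smooth. So it suffices to compute the order on a smoothing of
$C_0\cup C_1$ with smooth total space. There the polynomial is a section of
$f^*\cO(-1)\otimes\cO(Dp)$ with no zeros off $C_1$. This bundle has degree $-me$
on the $(-1)$-curve $C_1$. Hence the section vanishes to order $me$ along $C_1$,
and so does its value $a_D$ at $q$. The inequality holds because
$e<2\iota\leq d$.

\subsection{A vanishing lemma}
\begin{lemma}\label{lem:weights}
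Let $Y$ be a normal affine variety with a $\C^*$-action such that $\cO(Y)$ has
only nonnegative weights. Let $Z\subset Y$ be closed, invariant and of
codimension at least three. Then $H^1(Y\setminus Z,\cO)$ has only nonnegative
weights.
\end{lemma}
\begin{proof}
Let $\mu:\widetilde Y\to Y$ be an equivariant resolution. Grauert--Riemenschneider
vanishing and duality give
\[
R\mu_*\cO_{\widetilde Y}\cong
R\mathcal Hom(\mu_*\omega_{\widetilde Y},\omega_Y^\bullet)[-\dim Y].
\]
The local cohomology of $\omega_Y^\bullet$ along $Z$ lies in degrees at least
$-\dim Z$. Hence $H^i_Z(Y,R\mu_*\cO)=0$ for $i\leq2$, and
$H^1(\widetilde Y,\cO)$ surjects onto
$H^1(\widetilde Y\setminus\mu^{-1}Z,\cO)$. By normality and the Leray sequence,
the latter group contains $H^1(Y\setminus Z,\cO)$. So it is enough to treat
$H^1(\widetilde Y,\cO)$.

The action on $Y$ extends to a morphism $\mathbb A^1\times Y\to Y$. As $\mu$ is
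proper, the action on $\widetilde Y$ extends to a morphism $Y'\to\widetilde Y$,
where $Y'$ is smooth and $Y'\to\mathbb A^1\times\widetilde Y$ is proper and is an
isomorphism over $\C^*\times\widetilde Y$. So the coaction on
$H^1(\widetilde Y,\cO)$ factors through
$H^1(Y',\cO)=H^1(\widetilde Y,\cO)\otimes\C[\lambda]$. No negative power of
$\lambda$ occurs.
\end{proof}

\subsection{Extension from the boundary}
Let $S'\subset N_d(z)$ be the locus of free maps of type (ii). We write them as
$f_0\cup f_1$, and regard $f_0$ as a point of $N_{d_0}(z)$ by marking the node.

\begin{proposition}\label{prop:ext}
\leavevmode
\begin{enumerate}
\item Given $u_{d_0}\in H^0(N_{d_0}(z),L)$ for all $0<d_0<d$, there is
$u\in H^0(N_d(z),L)$ with $u(f_0\cup f_1)=u_{d_0}(f_0)$ on $S'$.
\item A section of $\cO$ or of $L$ on $N_d(z)$ which vanishes on $S'$ is zero. In
particular, every component of $N_d(z)$ meets $S'$.
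\item If $U\subset X^\circ$ is affine, every regular function on
$\ev^{-1}(U)\subset N_d(z)$ is integral over $\cO(U)$.
\item Every regular function on $N_d(z)$ is locally constant.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $I\subset\cO_W$ be the sheaf of functions $h$ for which $h^{D-1}/c$ is
regular. It is an ideal because $W$ is normal, and it does not depend on
$\hat y$. By \eqref{eq:order} it contains $\varepsilon$ near every point of type
(ii). Near a free point of type (ii), the space $\cT^\circ$ is smooth and
$I=(\varepsilon)$.

Take $U$ affine with $\cO(-1)|_U$ trivial. Let $W'$ be the normalization of the
cyclic cover $w^{D-1}=c$ of $W_U$. Give weight $k(D-1)$ to the functions of
weight $k$ on $W_U$, and weight $D$ to $w$. This defines a $\C^*$-action on $W'$
with nonnegative weights. The sheaf $w^{-1}I$ is an eigensheaf of the covering
group in $\cO_{W'}$, hence a direct summand. For $k\leq1$ we have $k(D-1)-D<0$.
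Now apply Lemma~\ref{lem:codim} to the components of $W'$, together with
normality for $H^0$ and Lemma~\ref{lem:weights} for $H^1$. We obtain
\begin{equation}\label{eq:vanish}
H^0(W^\circ_U,I)_k=H^1(W^\circ_U,I)_k=0\qquad(k=0,1),
\end{equation}
where the subscript $k$ denotes the part of weight $k$.

(1) Restriction to $C_0$ is an equivariant morphism from the subscheme
$\{\varepsilon=0\}$ of $\cT^\circ$ to $\bigsqcup R_{d_0}$. So the $u_{d_0}$
define a function of weight one on this subscheme, and hence a section of
$\cO/I$ on $W^\circ$. By \eqref{eq:vanish} it has a unique lift of weight one to
each $W_U^\circ$. The lifts glue, and they extend to $W$ by normality. The part
of $\cT$ over $N_d(z)$ is smooth and dense, so it maps to $W$. Pulling back
gives $u$.

(2) Take $U\subset X^\circ$ containing $z$. Then $W_U^\circ=\cT_U^\circ$ lies over
$N_d(z)$. It dominates every component, because every component meets $\Delta$
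and $\ev(\Delta)=z$. The given section defines an element of
$H^0(W_U^\circ,I)_k$ with $k\leq1$, which is zero.

(3) The function has weight zero on $W_U^\circ=\cT_U^\circ$, and it extends to
$W_U$. The ring $\cO(W_U)$ is finite over $\cO(A\times U)$, so its part of weight
zero is finite over $\cO(U)$.

(4) The function has weight zero on $R_d$. By Lemma~\ref{lem:codim} it extends to
the normalization of the closure of $R_d$ in $A$. As in (3), it is integral over
the weight zero part of $\cO(A)$, which is $\C$.
\end{proof}

\section{Recursion on the degree}\label{sec:rec}
\begin{theorem}\label{thm:rec}
Let $z$ be very general. Every $s\in H^0(\cK_z,L)$ extends to a unique compatible
system at $z$.
\end{theorem}
\begin{proof}
The section $s$ gives $s_d$ for $d<2\iota$, and \eqref{eq:compatible} imposes no
condition in total degree less than $2\iota$. Let $d\geq2\iota$, and assume that
the system has been constructed in degrees less than $d$. Condition
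\eqref{eq:compatible} prescribes $\pi^*s_d$ on $S'$, so uniqueness follows from
Proposition~\ref{prop:ext}(2). For existence, let $u$ be given by
Proposition~\ref{prop:ext}(1) with $u_{d_0}=\pi^*s_{d_0}$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:onS}
u(b\cup g)=(\pi^*s_{d-e})(b)
\end{equation}
whenever $b\in N_{d-e}(z)$ and $g\in N_e(\ev(b))$. Here the second marked point
of $g$ serves as $q$.

If $e<2\iota$, this holds on the dense subset $S'$, and hence everywhere. Let
$e\geq2\iota$. The space of pairs $(b,g)$ is smooth over $N_{d-e}(z)$. So by
density we may assume that $z'=\ev(b)$ is very general. Fix $b$. By
Proposition~\ref{prop:ext}(4) at $z'$, the left side of \eqref{eq:onS} is a
locally constant function of $g\in N_e(z')$. By Proposition~\ref{prop:ext}(2) we
may therefore assume that $g=g_0\cup g_1$, with $g_1$ short and carrying $q$. The
short case gives $u(b\cup g)=s_{d-\deg g_1}(b\cup g_0)$. By induction this equals
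$(\pi^*s_{d-e})(b)$.

\emph{Step 2.} We claim that $u$ vanishes on $\Delta$. The restriction $u|_\Delta$
is a regular function on $M_d(z)$. It is locally constant by
Proposition~\ref{prop:ext}(4), so we need one zero on each component.

Each component contains a curve $f_0\cup f_1$ with $f_0$ irreducible and $f_1$
short. The space of pointed short curves attached to $f_0$ is proper over the
domain of $f_0$, and it is smooth over that domain at $f_1$. So we can slide the
node to $p$. In the limit the short curve passes through $z$, and hence is free.
Thus the same component of $M_d(z)$ contains a curve on which $p$ lies on a
contracted component $C_0$ with two tails.

Let $q$ move along $C_0$. On this curve in $N_d(z)$, the bundle
$L=\pi^*L(\Delta)$ has degree one. When $q$ reaches either node, we obtain a
point $b\cup g$ as in Step 1 with $b\in\Delta$, and $u$ vanishes there by
\eqref{eq:onS}. So $u$ has two zeros on $C_0$. It therefore vanishes on $C_0$,
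and in particular at $q=p$.

By Step 2 we have $u=\pi^*s_d$ for some $s_d\in H^0(M_d(z),L)$. Then
\eqref{eq:onS} gives \eqref{eq:compatible} in total degree $d$.
\end{proof}

\section{Transport along rational curves}\label{sec:transport}
Fix a very general point $x$, a section $s\in H^0(\cK_x,L)$, and the compatible
system $(s_d)$ extending it. Write $M_d=M_d(x)$, $N_d=N_d(x)$ and
$N_d^\circ=\ev^{-1}(X^\circ)$. Local constructions are made in the \'etale
topology, so their results are algebraic.

\subsection{Construction of the transport}
Let $b_0\in N_d$ and $\pi(b_0)=(C,p,f)$. Choose non-special points
$p_1,\dots,p_r\in C$, different from the image of $q$, at which $f$ is an
immersion. Choose hypersurfaces $H_i\subset X$ meeting $f$ transversally at
$p_i$. Consider a stable map close to $f$, or close to $b\cup g$ with $b$ near
$b_0$. It meets $H_i$ at a unique point near $p_i$. Mark these points, record
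their images in $X$, forget the map and stabilize the curve. This defines local
morphisms
\[
\rho:M_d\longrightarrow\Mbar_{0,1+r}\times X^r,\qquad
\rho:M_{d+e}\longrightarrow\Mbar_{0,1+r}\times X^r .
\]
The differential of the stabilization at $p$ is a map $\rho^*L\to L$. For a
local section $\sigma$ of $L$ on the target, we write $\rho^*\sigma$ for the
resulting section of $L$.

Take so many points on each non-contracted component that $(C,p,p_1,\dots,p_r)$
is stable and no nonzero section of $f^*T_X$ vanishes at all the $p_i$. Then, on
$M_d$ near $f$, the map $\rho$ is an immersion and $\rho^*L=L$. So we can choose
$\sigma$ with
\[
s_d=\rho^*\sigma\quad\text{near } f .
\]
By \eqref{eq:compatible}, the section $s_{d+e}-\rho^*\sigma$ vanishes along the
gluing map $\gamma$. Its normal derivative is a section
\begin{equation}\label{eq:Phi}
\Phi\in H^0\big(B\times_XG_e,\ (L\otimes L')\boxtimes L\big),
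\end{equation}
where $B$ is a neighborhood of $b_0$. The same $B$ and $\sigma$ serve for all
$e$.

\begin{lemma}\label{lem:Phi}
Let $b\in B$ have irreducible domain, and let $z=\ev(b)$. Trivialize
$L\otimes L'$ at $b$ by $\vartheta$.
\begin{enumerate}
\item The sections $g\mapsto\Phi(b,g)$ form a compatible system at $z$.
\item Another choice of $\rho$ and $\sigma$ changes it by a linear system.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By density it suffices to compare $\Phi(b,g\cup h)$ with $\Phi(b,g)$ for
irreducible $g$. We may compute the former on a family which smooths the node
between $b$ and $g$ and keeps the node between $g$ and $h$. On this family,
removing $h$ changes neither $s$ nor $\rho^*\sigma$.

(2) Adding points $p_i$ and pulling back $\sigma$ does not change $\Phi$. By
comparing both choices with a third, general one, we may assume that they have
the same $\rho$. So let $\sigma$ vanish on $\rho(M_d)$. We must show that the
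normal derivative of $\rho^*\sigma$ at $b\cup g$ is a linear function of the
tangent vector of $g$. We may assume $g$ irreducible.

Write $b=(\PP^1,\infty,0,f)$, and take a one-parameter smoothing of $b\cup g$ in
$M_{d+e}$ with smooth total space. This surface is the blow-up of
$\PP^1\times(\text{disc})$ at $(t,\varepsilon)=(0,0)$. Near the node it has
coordinates $t$ and $t'=\varepsilon/t$. The map to $X$ is $F(t,t')$, with
$F(t,0)=f(t)$ and $F(0,t')=g(t')$. Hence
\[
\dot f(t)=\frac{\partial}{\partial\varepsilon}F(t,\varepsilon/t)\Big|_{\varepsilon=0}
=\frac1t\,\frac{\partial F}{\partial t'}(t,0).
\]
So $\dot f$ is a section of $f^*T_X([0]-[\infty])$ whose residue at $0$ is
$g'(0)$. The derivative of $\rho$ along the family is the image of $\dot f$ under
a linear map which does not depend on $g$. The sections without a pole give
tangent vectors to $M_d$, and $d\sigma$ kills their images. Therefore the
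derivative of $\rho^*\sigma$ is a linear function of the residue $g'(0)$.
\end{proof}

Restrict \eqref{eq:Phi} to short curves $g$ and reduce modulo covectors. The
points with irreducible domain are dense. So by Lemma~\ref{lem:Phi}(2) the
results glue to a section $[\Phi]$ of $L\otimes L'\otimes\ev^*\cE$ on
$N_d^\circ$. We define the \emph{transport} of $s$ to be
\[
\varphi=[\Phi]/\vartheta .
\]

\begin{proposition}\label{prop:transport}
\leavevmode
\begin{enumerate}
\item $\varphi$ is a regular section of $\ev^*\cE$ on $N_d^\circ$.
\item If $b'$ is obtained from a curve $b\in N_d^\circ$ with irreducible domain by
attaching a free tail away from $p$ and $q$, then $\varphi(b')=\varphi(b)$.
\item On $\Delta$ we have $\varphi=[s]\in\cE_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each statement can be checked at the general points of a boundary divisor. For
(1), we must show that $[\Phi]$ vanishes on $S$.

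In (1) and (2) the underlying one-pointed curve is $f_0\cup f_1$, with $p$ on
$f_0$. Let $\eta$ be the smoothing parameter of its node. It is the pullback by
$\rho$ of a local equation of a boundary divisor, which we also call $\eta$.
Using only the points $p_i$ on $f_0$, choose $\sigma_0$ representing $s$ near
$f_0$, and pull it back to the target of $\rho$. By \eqref{eq:compatible},
$s-\rho^*\sigma_0$ is divisible by $\eta$ near $f_0\cup f_1$. So we may take
$\sigma=\sigma_0+\eta\sigma_1$. Then, along $\eta=0$, the section $\Phi$ is the
derivative of $s-\rho^*\sigma_0$ on a family which smooths the node at $g$ and
keeps $\eta=0$.

In (1), the curve $g$ is attached to $f_1$. On such a family both $s$ and
$\rho^*\sigma_0$ equal the value of $s$ on the component containing $p$. So
$\Phi=0$. In (2), the curve $g$ is attached to $f_0$. Removing $f_1$ changes
neither $s$ nor $\rho^*\sigma_0$. So $\Phi$ takes the same value as for $f_0$
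alone, and so does $\vartheta$.

(3) For $b\in\Delta$, the curve $b\cup g$ has a contracted component carrying $p$
and two nodes. Smooth only the node at $g$, with local equation
$tt'=\varepsilon$, where $t'$ is a coordinate on $g$. On this family the
stabilization contracts the component containing $p$, so $\rho^*\sigma=0$. Write
$s_e(g)=a\,dt'$. By \eqref{eq:compatible}, the value of $s_{d+e}$ on the family is
\[
(a+O(\varepsilon))\,dt'=(a\varepsilon+O(\varepsilon^2))\,d(1/t).
\]
In the conormal bundle, $\varepsilon$ corresponds to $dt\otimes dt'$. Hence
$\Phi(b,g)=\vartheta\otimes s_e(g)$.
\end{proof}

\subsection{Independence of the curve}
For a component $N$ of some $N_d$ with $d\geq2\iota$, let $\Gamma(N)$ be the
closure of $\varphi(N\cap N_d^\circ)$ in the total space of $\cE$. It is
irreducible. By Proposition~\ref{prop:ext}(3), the projection
$\Gamma(N)\to X^\circ$ is finite.

Fix such a component $N$ containing a very free curve, and put
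$\Gamma=\Gamma(N)$. Then $\ev$ is dominant on $N$, so $\dim\Gamma=n$. Suppose that
a component $N'$ contains a curve obtained by attaching a free tail, away from
$p$ and $q$, to a member of $N$ with irreducible domain. Then
\begin{equation}\label{eq:same}
\Gamma(N')=\Gamma .
\end{equation}
Indeed, the tail follows every small deformation of that member. So
Proposition~\ref{prop:transport}(2) gives $\Gamma\subset\Gamma(N')$, and
$\Gamma(N')$ is irreducible of dimension at most $n$.

\begin{lemma}\label{lem:single}
$\Gamma$ is the graph of a section $\bar\varphi\in H^0(X^\circ,\cE)$.
\end{lemma}
\begin{proof}
We must show that $\Gamma\to X^\circ$ has degree one. Suppose not. Since $X$ is
simply connected, purity shows that the normalization of $X$ in the function
field of $\Gamma$ is branched along a divisor. This divisor is ample, since the
Picard number is one. Let $g:\PP^1\to X$ be a general free curve. By (F3), the
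pullback of $\Gamma$ to $g$ has nontrivial monodromy.

Choose a general point $y$ of $g$. Then $\Gamma$ is \'etale over $y$, and each
point of the fiber $\Gamma_y$ equals $\varphi(b)$ for some $b\in N$ with
irreducible domain. Form the one-pointed curve $b\cup g$, and let a new second
marked point move over it. This gives a connected curve in one component $N'$,
to which \eqref{eq:same} applies. Along the part of this curve over $X^\circ$,
the section $\varphi$ is regular with values in $\Gamma$. By
Proposition~\ref{prop:transport}(2) and continuity, its value at the node is
$\varphi(b)$. So its restriction to $g$ is a rational section of the pullback of
$\Gamma$ through the chosen point of $\Gamma_y$. As that point was arbitrary, the
monodromy is trivial. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:cover}
For every $z\in X$ there is a component $N'$ with $\Gamma(N')=\Gamma$ and a point
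$b\in N'$ with irreducible domain, such that $\ev(b)=z$ and $\ev$ is smooth at
$b$.
\end{lemma}
\begin{proof}
Take a member of $N$ with irreducible domain. By (F1) we can attach, at a general
point of it, a very free curve passing through $z$. Move $q$ to a point of this
tail lying over $z$. The resulting stable map $(C,p,q,f)$ lies in a component
$N'$ satisfying \eqref{eq:same}, and $H^1(C,f^*T_X(-p-q))=0$. Hence $\ev$ is
smooth there, and the node can be smoothed with $f(p)$ and $f(q)$ fixed.
\end{proof}

\subsection{Proof of Main Theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $\xi\in T_x^*X$ gives the zero section on $\cK_x$. By uniqueness in
Theorem~\ref{thm:rec}, $\xi$ kills the tangent vector of every free curve through
$x$. So $\xi=0$ by (F1), and \eqref{eq:main} is injective. For surjectivity we
keep the notation above and show that $[s]=0$.

By Lemma~\ref{lem:cover}, we can cover \emph{all} of $X$ by classical open sets
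$U_\alpha$ carrying holomorphic sections $b_\alpha$ of $\ev$, with the following
properties. The curves $b_\alpha(z)$ have irreducible domain, they lie in a
component $N'$ with $\Gamma(N')=\Gamma$, and they lie in a single chart $B$ as in
\eqref{eq:Phi}. For $g\in G_e$ with marked point over $z\in U_\alpha$, put
\[
\Phi_\alpha(g)=\Phi(b_\alpha(z),g)/\vartheta .
\]
This is a holomorphic section of $L$ on the part of $G_e$ over $U_\alpha$. For
$z\in U_\alpha\cap X^\circ$, its restriction to $\cK_z$ represents
$\bar\varphi(z)\in\cE_z$.

Let $z\in U_\alpha\cap U_\beta$ be very general. By Lemma~\ref{lem:Phi}(1), the
difference $\Phi_\alpha-\Phi_\beta$ is a compatible system at $z$. On $\cK_z$ it
agrees with a linear system. By uniqueness in Theorem~\ref{thm:rec}, it is linear
on curves of all degrees.

It follows that there are holomorphic one-forms $\omega_{\alpha\beta}$ on
$U_\alpha\cap U_\beta$ with
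\begin{equation}\label{eq:cocycle}
\Phi_\alpha(g)-\Phi_\beta(g)=\omega_{\alpha\beta}\circ dg_p
\end{equation}
for all free $g$ over $U_\alpha\cap U_\beta$. To see this near a given point, use
(F1) and the smoothness of $G_e\to X$ to choose $n$ local families of free curves
whose tangent vectors form a frame of $T_X$. Define $\omega_{\alpha\beta}$ by
\eqref{eq:cocycle} on these families. Then \eqref{eq:cocycle} holds over very
general points, and by density it holds everywhere. By (F1) again,
\eqref{eq:cocycle} determines $\omega_{\alpha\beta}$. So the local definitions
agree, and the forms are a \v Cech cocycle. Let
$\omega\in H^1(X,\Omega_X^1)$ be its class.

Let $g:\PP^1\to X$ be a free short curve of degree $e$. Moving the marked point
gives a curve $\PP^1\to G_e$ on which $L$ is $\Omega^1_{\PP^1}$. The
$\Phi_\alpha$ restrict to local one-forms on $\PP^1$ whose differences are the
$g^*\omega_{\alpha\beta}$. So $g^*\omega=0$. Since $g^*c_1(X)\neq0$,
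\eqref{eq:h11} gives $\omega=0$.

After refining the cover, we can therefore subtract one-forms from the
$\Phi_\alpha$ so that they glue to a section of $L$ on $G_e$, for each
$e<2\iota$. These sections still represent $\bar\varphi$. They vanish, because
$G_e$ is covered by curves on which $L$ has degree $-2$. Thus $\bar\varphi=0$, and
so $\varphi=0$ on $N\cap N_d^\circ$. This set meets $\Delta$, where
$\varphi=[s]$ by Proposition~\ref{prop:transport}(3). Hence $[s]=0$.

Finally, let $\mathcal C$ be the image under $\tau_x$ of a union of components of
$\cK_x$. A section of $\cO(1)$ on $\mathcal C$ pulls back to a section of $L$ on
those components, which we extend by zero to $\cK_x$. So it is the restriction
of a linear form.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lines}]
Put $a=\dim\mathcal L$. The lines of $\mathcal L$ belong to a covering family of
lines of anticanonical degree $a+2\geq(n+3)/2$. By a theorem of Beltrametti,
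Sommese and Wi\'sniewski \cite{BSW}, the class of such a family spans an extremal
ray. Let $F$ be the fiber through $y$ of the contraction of this ray. It is a
Fano manifold with $-K_F$ numerically equivalent to $\cO_F(a+2)$. So its
pseudoindex is $a+2\geq(\dim F+3)/2$. The variety $\mathcal L$ is a component of
the space $\cK_y$ of $F$, and $L$ restricts to $\cO_{\mathcal L}(1)$. Now apply
Theorem~\ref{thm:main} to $F$.
\end{proof}

\section{An example}\label{sec:example}
Let $a,b\geq2$ and $n=2(a+b)$. The Segre variety $\PP^a\times\PP^b$ is the variety
of lines through a point of a Grassmannian. It spans a projective space of
dimension $ab+a+b>n-1$, and its secant variety has dimension $n-1$. So it
projects isomorphically onto a subvariety $Z\subset\PP^{n-1}$ of dimension $n/2$.
This $Z$ is smooth, irreducible and nondegenerate, but not linearly normal. It
has the right dimension to be the variety of lines through a general point of a
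prime Fano $n$-fold of index $n/2+2$. By Corollary~\ref{cor:lines}, no such
manifold exists.

On the other hand, $Z$ does occur as a variety of minimal rational tangents.
Regard $\PP^{n-1}$ as a hyperplane in $\PP^n$, and let $\widetilde\PP$ be the
blow-up of $\PP^n$ along $Z$. Let $x$ be a point off the hyperplane. A curve of
projective degree $k$ through $x$ meets $Z$ with total multiplicity at most $k$.
So its strict transform has anticanonical degree at least
\[
k(n+1)-k\Big(\frac n2-1\Big)=k\Big(\frac n2+2\Big).
\]
The minimum $n/2+2$ is attained exactly by the lines joining $x$ to $Z$, and their
tangent directions form a copy of $Z\subset\PP^{n-1}$.

Thus every rational curve through a general point of $\widetilde\PP$ has degree at
least $(n+3)/2$, and yet linear normality fails. The lines in the fibers of the
exceptional divisor have degree $n/2-1$, which violates \eqref{eq:hyp}. So
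Theorem~\ref{thm:main}, although it concerns a general point, depends on the
rational curves which miss that point.

\end{document}
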